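\documentclass[11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Reflected Brownian motion on the range of super-Brownian motion\\
and the ant in the labyrinth in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}
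\maketitle

\begin{abstract}
In $d=2$ and $d=3$ the range of super-Brownian motion is the closure of the open set $\Omega$ on which the local time is positive. The boundary of $\Omega$ is fractal. We prove that functions smooth on $\R^d$ are nevertheless dense in $H^1(\Omega)$, so that the range carries a canonical reflected Brownian motion. We then show that this process is the scaling limit of simple random walk on the trace of a critical branching random walk with $n$ particles in $\Z^d$. Space is scaled by $n^{1/4}$ and time by $n^{1/2}$, with explicit constants.
\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}
The large scale shape of a critical branching random walk is described by super-Brownian motion, which we construct from the Brownian snake (Le Gall (1999), Ch.~IV). Under the excursion measure $\N_y$, a trajectory $\omega=(W_s)_{0\le s\le\sigma}$ is a continuous family of paths $W_s:[0,\zeta_s]\to\R^d$ starting at $y$, and $W_s,W_{s'}$ agree up to time $\min_{[s,s']}\zeta$. With $\hat W_s=W_s(\zeta_s)$, the total occupation measure and the range are
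\[
I(\phi)=\int_0^\sigma\phi(\hat W_s)\,ds,\qquad \cR=\hat W([0,\sigma])=\operatorname{supp}I .
\]
Under $\N^{(1)}=\N_0(\,\cdot\mid\sigma=1)$, the measure $I$ is the integrated super-Brownian excursion (ISE). A Poisson superposition of trajectories with intensity $\N_0$ gives super-Brownian motion started from a unit mass at $0$, whose law we denote by $P_{\delta_0}$.

For $d\le3$ the measure $I$ has a density $L$, the local time (Sugitani (1989)). Hong (2018) determined its singularity at the origin under $P_{\delta_0}$, and proved in his Theorem 1.1 that it is continuous on all of $\R^d$ under $\N_y$. Thus
\[
\Omega=\{x:L^x>0\}
\]
is open, and $\cR=\overline\Omega$. Under $P_{\delta_0}$, $\Omega$ is the union of these sets over all trajectories. The boundary has dimension $4-2\sqrt2$ if $d=2$ and $(9-\sqrt{17})/2$ if $d=3$; see Mytnik and Perkins (2019) and Hong, Mytnik and Perkins (2020). This paper is about diffusion in $\Omega$.

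Our motivation is de Gennes' problem of the ``ant in the labyrinth'', that is, of random walk on a large critical cluster. Fix an offspring law with mean $1$, variance $\sigma_0^2>0$ and a finite exponential moment. Let $T_n$ be the Galton--Watson tree conditioned to have $n$ vertices, where $n$ runs over the values for which this is possible. Attach independent simple random walk steps in $\Z^d$ to its edges, and let $S_v$ be the sum of the steps from the root to $v$. The \emph{trace} $G_n$ is the graph with vertex set $V_n=\{S_v:v\in T_n\}$ whose edges are the lattice edges used by these steps. Let $Z^n$ be simple random walk on $G_n$ started at $0$. In high dimensions its limit is the Brownian motion on ISE constructed by Croydon (2009), which is the image of a diffusion on the genealogical tree.

\begin{thmA}[Ben Arous, Cabezas and Fribergh (2019)]
Let $d>14$. Under the annealed law, $(n^{-1/4}Z^n_{tn^{3/2}})_{t\ge0}$ converges in distribution to Brownian motion on ISE, up to constant changes of scale in space and time.
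\end{thmA}

In low dimensions the trace has loops at all scales. J\'arai and Nachmias (2014) showed that for $d\le5$ even the space-time trace has a resistance of smaller order than that of the tree. For $d\le3$, Le Gall and Lin (2015) proved that $n^{-d/4}\#V_n$ converges in law to a multiple of the volume of $\cR$. We know of no earlier scaling limit for $Z^n$ when $d=2$ or $3$.

\subsection{Main results}
From now on $d=2$ or $3$. Let $H^1(\Omega)$ be the space of $f\in L^2(\Omega)$ whose distributional gradient in $\Omega$ is in $L^2(\Omega)$.

\begin{theorem}\label{t1.1}
The following hold $\N_0$-a.e., $\N^{(1)}$-a.s.\ and $P_{\delta_0}$-a.s.
\begin{enumerate}[(a)]
\item $\Omega$ is connected, $0\in\Omega$, and $\partial\Omega$ has zero volume.
\item The restrictions to $\Omega$ of functions in $C^\infty(\R^d)$ are dense in $H^1(\Omega)$.
\end{enumerate}
\end{theorem}

For any bounded open set with properties (a) and (b), the form
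\[
\cE(f,g)=\frac12\int_\Omega\nabla f\cdot\nabla g\,dx,\qquad f,g\in H^1(\Omega),
\]
is a regular, strongly local Dirichlet form on $L^2(\overline\Omega,dx)$. It defines a conservative diffusion in $\overline\Omega$ from every starting point outside a polar set, and this diffusion is a Brownian motion until it hits $\partial\Omega$ (Fukushima, Oshima and Takeda (2011), Chs.~4 and 7). This is \emph{reflected Brownian motion} in $\Omega$. To start it at $0$, run a Brownian motion until it leaves a small ball around $0$; the exit distribution charges no polar set. Let $\bQ^\Omega$ be the resulting law on $C([0,\infty),\R^d)$.

Put $N=(2/(d\sigma_0))^{1/2}n^{1/4}$. Let $\bQ^n$ be the conditional law, given $G_n$, of the linearly interpolated process $(N^{-1}Z^n_{dN^2t})_{t\ge0}$.

\begin{theorem}\label{t1.2}
Let $d=2$ or $3$, and let $\cR$ and $\Omega$ be sampled under $\N^{(1)}$. Then
\[
\big(N^{-1}V_n,\ \bQ^n\big)\xrightarrow{\ d\ }\big(\cR,\ \bQ^\Omega\big)\quad\text{as }n\to\infty,
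\]
for the Hausdorff topology in the first coordinate and the weak topology in the second. The same holds for the walk on the subgraph of $\Z^d$ induced by $V_n$.
\end{theorem}

\begin{remark}
(a) The walk is diffusive, with time scale $n^{1/2}$ in place of the $n^{3/2}$ of Theorem A. The limit is reversible with respect to Lebesgue measure on $\cR$.

(b) The main difficulty is Theorem \ref{t1.1}(b). Distant branches of the tree can come close to the same boundary point. A priori the lattice walk might pass between them at places where a diffusion in $\Omega$ cannot, as it would across a slit in a disc. Burdzy and Chen (2008) proved an invariance principle for deterministic domains under a density assumption like (b), and gave a domain for which the invariance principle fails. Since $\partial\Omega$ has dimension larger than $d-1$, it cannot be neglected on account of its size.

(c) The proof uses the value of the exponent $\alpha_*$ for which $\dim\partial\Omega=4-\alpha_*$. We need $\alpha_*>d/2$. For $d=3$ there is little room, as $\alpha_*=(\sqrt{17}-1)/2=1.5615\ldots$

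(d) For $d\ge4$ there is no local time, $\cR$ has zero volume, and our method does not apply. We leave the critical case $d=4$ as an open problem.
\end{remark}

\noindent\textbf{Convention on Constants.} The letters $c,C$ stand for positive finite constants that need not be the same at each occurrence. We write $C(\omega)$ for a constant that depends on the trajectory.

\medskip\noindent\textbf{Notations.} $B(x,r)$ is the open ball, $\bar B(x,r)$ is its closure, and the centre is omitted when it is $0$. We write $|U|$ for Lebesgue measure and $\delta_U(z)=\dist(z,U^c)$. Throughout, $r_k=2^{-k}$ and $\gamma=1/100$. Under $P_y$, $\xi$ is a Brownian motion started at $y$.

\medskip\noindent\textbf{Organization of the paper.} Section 2 derives Theorem \ref{t1.1}(b) and Theorem \ref{t1.2} from two propositions. Section 3 shows that ancestral paths stay inside $\Omega$, which gives Theorem \ref{t1.1}(a) and a Poincar\'e inequality. Section 4 shows that two ranges which touch must overlap. Section 5 combines these estimates over many scales to prove the first proposition. The second concerns discrete local times and is proved in Section 6.

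\section{Proof of the Main Results}

\subsection{Density of smooth functions (Theorem \ref{t1.1})}
The statements of Theorem \ref{t1.1} are invariant under dilations, so the case of $\N^{(1)}$ follows from that of $\N_0$ by disintegrating with respect to $\sigma$. Part (a) is proved in Section 3. For part (b) we cover $\partial\Omega$ by balls in which $f$ can be replaced by a locally constant function at a controlled cost.

\begin{definition}
Let $O$ be a bounded open set and $M\ge1$. The ball $B(x,r)$ is \emph{$M$-good} for $O$ if the following holds. For every $f\in H^1(O)$ with $|f|\le1$ there are Lipschitz functions $\chi:\R^d\to[0,1]$ and $h:\R^d\to[-1,1]$ such that $\chi=1$ on $B(x,r/4)$, $\chi=0$ off $B(x,r/2)$, $\nabla h=0$ on $O\cap B(x,r/2)$, and
\begin{equation}\label{e2.1}
\int_O|\nabla\chi|^2|f-h|^2\le M\int_{O\cap B(x,Mr)}(\delta_O/r)^\gamma|\nabla f|^2 .
\end{equation}
\end{definition}

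Let $\mathcal L_n$ be the set of $x\in(r_n/8)\Z^d$ such that $B(x,r_n/4)$ meets $\partial\Omega$. Let $\mathcal Z_{k,n}$ be the set of $x\in\mathcal L_n$ for which none of the balls $B(x,r_j)$, $k\le j<n$, is $M$-good for $\Omega$.

\begin{proposition}\label{p2.1}
There is a constant $M$ such that, $\N_0$-a.e.\ and $P_{\delta_0}$-a.s., for all large $k$,
\[
\liminf_{n\to\infty}\,r_n^{d-2}\,\#\mathcal Z_{k,n}=0 .
\]
\end{proposition}
\noindent This is proved in Section 5.

\begin{proof}[Proof of Theorem \ref{t1.1}(b)]
Let $H$ be the closure in $H^1(\Omega)$ of the restrictions of smooth functions. It contains the restrictions of Lipschitz functions on $\R^d$, and all functions in $H^1(\Omega)$ with compact support in $\Omega$. By truncation it suffices to show that every $f\in H^1(\Omega)$ with $|f|\le1$ lies in $H$.

If $\nabla h=0$ on $\Omega\cap\{\chi\neq0\}$ and $\tilde f=\chi^2h+(1-\chi^2)f$, then convexity of the square gives
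\begin{equation}\label{e2.2}
|\nabla\tilde f|^2=\big|(1-\chi^2)\nabla f+2\chi(h-f)\nabla\chi\big|^2\le|\nabla f|^2+4|\nabla\chi|^2|f-h|^2 .
\end{equation}

Fix a large $k$, and choose $n>k$ with $r_n^{d-2}\#\mathcal Z_{k,n}\le1$. For each $k\le j<n$ take a maximal $r_j/8$-separated set of points $x\in\mathcal L_n$ for which $B(x,r_j)$ is $M$-good. Let $\mathcal B$ be the resulting family of good balls. The concentric balls of one quarter the radius, together with the balls $B(x,r_n/4)$ for $x\in\mathcal Z_{k,n}$, cover $\partial\Omega$.

Choose $l=l(M)$ with $\sum_{p\ge1}(2^{1-lp})^\gamma\le1/(8M)$. By separation, we can split $\mathcal B$ into at most $C(M)$ classes with two properties. Within a class, different radii differ by a factor at least $2^l$, and different balls of the same radius $r$ have centres more than $4Mr$ apart.

List one class as $B(x_i,t_i)$, $i\ge1$, in order of increasing radius, and let $f_0=f$. Apply the definition of a good ball to $f_{i-1}$ to obtain $\chi_i,h_i$, and put
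\[
f_i=\chi_i^2h_i+(1-\chi_i^2)f_{i-1},\qquad e_i=4|\nabla\chi_i|^2|f_{i-1}-h_i|^2,\qquad w_i=(\delta_\Omega/t_i)^\gamma1_{B(x_i,Mt_i)} .
\]
By \eqref{e2.1} and \eqref{e2.2},
\begin{equation}\label{e2.3}
\int_\Omega e_i\le4M\int_\Omega w_i\Big(|\nabla f|^2+\sum_{j<i}e_j\Big).
\end{equation}
At a given point, at most one $w_i$ of each radius is nonzero, and it has $t_i\ge\delta_\Omega/(M+1)$. Hence $\sum_iw_i\le C(M)$. On the support of $e_j$ we have $\delta_\Omega\le2t_j$, and $w_i=0$ if $i\ne j$ and $t_i=t_j$. Hence $\sum_{i>j}w_i\le1/(8M)$ there. Summing \eqref{e2.3} gives
\[
\sum_i\int_\Omega e_i\le C(M)\int_\Omega|\nabla f|^2+\frac12\sum_j\int_\Omega e_j .
\]
So treating one class multiplies the energy by at most $C(M)$. Treat all the classes in turn. Finally, for each $x\in\mathcal Z_{k,n}$, make the same modification with $h=0$ and a cutoff $\chi$ for $B(x,r_n)$ satisfying $|\nabla\chi|\le4/r_n$. By \eqref{e2.2}, each of these steps adds at most $Cr_n^{d-2}$ to the energy.

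Call the result $g_k$. Then $|g_k|\le1$, and $\int_\Omega|\nabla g_k|^2$ is bounded uniformly in $k$. Near each point of $\partial\Omega$, $g_k$ agrees with a Lipschitz function on $\R^d$: this becomes true at a step where $\chi=1$ near the point, and later steps preserve it. A partition of unity now shows that $g_k\in H$. Since $g_k=f$ on $\{\delta_\Omega>2r_k\}$, we have $g_k\to f$ in $L^2(\Omega)$, and therefore weakly in $H^1(\Omega)$. As $H$ is weakly closed, $f\in H$.
\end{proof}

\subsection{Convergence of the random walk (Theorem \ref{t1.2})}
Let $\mathsf G_N$ be subgraphs of $N^{-1}\Z^d$ without isolated vertices, for a sequence $N\to\infty$. We say that they \emph{fill} a bounded open set $O$ if $\max_{x\in\mathsf G_N}\dist(x,O)\to0$ and if, for each compact $F\subset O$, all lattice edges meeting $F$ belong to $\mathsf G_N$ for large $N$. The next result is proved in Section 6.

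\begin{proposition}\label{p2.2}
Every sequence of values $n\to\infty$ has a subsequence along which the traces $G_n$ and a snake with law $\N^{(1)}$ can be coupled so that, a.s., the graphs $N^{-1}G_n$ fill $\Omega$.
\end{proposition}

The following deterministic statement is a variant of the invariance principle of Burdzy and Chen (2008). We include a proof because our graphs are arbitrary near the boundary.

\begin{lemma}\label{l2.3}
Let $\Omega$ be a bounded open set with properties (a) and (b) of Theorem \ref{t1.1}, and let $\mathsf G_N$ fill $\Omega$. Then simple random walk on $\mathsf G_N$, started at $0$ and making $dN^2$ steps per unit time, converges in law to $\bQ^\Omega$.
\end{lemma}

\begin{proof}
By the law of large numbers we may use the continuous time walk with total jump rate $dN^2$. It is reversible for $m_N(x)=N^{-d}\deg(x)/(2d)$, with Dirichlet form
\[
\cE_N(f,f)=\tfrac12N^{2-d}\sum_{\text{edges }\{x,y\}}(f(x)-f(y))^2 .
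\]
Since $|\partial\Omega|=0$, for each $\eps>0$ there is a compact $F\subset\Omega$ with
\begin{equation}\label{e2.4}
\limsup_N m_N(F^c)\le\eps .
\end{equation}
Extend functions on the vertices to be constant on lattice cubes. Write $f_N\to f$ if the $f_N$ are uniformly bounded and converge to $f$ in $L^2_{\rm loc}(\Omega)$.

Let $U_N$ and $U$ be the $1$-resolvents of $\cE_N$ and $\cE$, and suppose $f_N\to f$. The functions $u_N=U_Nf_N$ are uniformly bounded and have bounded energy. Apply Rellich's theorem on compact subsets of $\Omega$. Along a subsequence, $u_N\to u\in H^1(\Omega)$, and the difference quotients converge to $\nabla u$ weakly in $L^2_{\rm loc}(\Omega)$. For $\phi\in C^\infty(\R^d)$,
\[
m_N(u_N\phi)+\cE_N(u_N,\phi)=m_N(f_N\phi).
\]
By \eqref{e2.4} and Cauchy--Schwarz, the terms outside $F$ contribute at most $C\sqrt\eps$ in the limit. Hence $\int_\Omega u\phi+\cE(u,\phi)=\int_\Omega f\phi$. By property (b) this holds for all $\phi\in H^1(\Omega)$, so $u=Uf$. Thus $U_Nf_N\to Uf$.

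The function $x\mapsto e^{-t(1/x-1)}$ is a uniform limit of polynomials on $[0,1]$. So, by the spectral theorem, the semigroups converge in the same sense. It follows that the finite-dimensional distributions converge whenever the initial measures converge weakly and are bounded by $Cm_N$.

These laws are also tight, with continuous limits. Indeed, under $m_N$ the increments of the walk are the sum of a forward and a backward martingale increment (Lyons and Zheng (1988)). Both martingales have jumps at most $1/N$, and predictable quadratic variations that grow at a bounded rate.

It remains to start at $0$. Fix $\bar B(\eps)\subset\Omega$ and $t_0>0$. Until it leaves this ball, the walk is the free walk on $N^{-1}\Z^d$. Consider the event that it has not left by time $t_0$. On this event its law at time $t_0$ is at most $C(t_0)m_N$, and converges to the Brownian counterpart by Donsker's theorem. By the Markov property, the path after $t_0$ then converges on this event. The probability of the event tends to $1$ as $t_0\to0$, uniformly in $N$. Let $t_0\to0$ and then $\eps\to0$.
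\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.2}]
Lemma \ref{l2.3}, applied to the graphs formed by the lattice edges inside $\Omega$, shows that $\bQ^\Omega$ is a measurable function of the snake. In the coupling of Proposition \ref{p2.2} we have $N^{-1}V_n\to\cR$ a.s., and $\bQ^n\to\bQ^\Omega$ a.s.\ by Theorem \ref{t1.1} and Lemma \ref{l2.3}. The limit law does not depend on the subsequence. If the traces fill $\Omega$, so do the induced subgraphs.
\end{proof}

\section{Ancestral Paths and a Poincar\'e Inequality}

\subsection{Preliminaries}
Besides the continuity of $L$, we use the following facts. The normalization is that of Le Gall (1999), and $\lambda_0=(4-d)/2$.

\begin{enumerate}[(S1)]
\item The family $(\N_y)$ is covariant under isometries. Dilating space by $b$, lifetimes by $b^2$ and the time $s$ by $b^4$ maps $\N_y$ to $b^2\N_{by}$. We have $\N_0(\cR\not\subset B(r))=Cr^{-2}$ and
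\[
\N_y(x\in\cR)=\N_y(x\in\Omega)=\lambda_0|x-y|^{-2},\qquad x\ne y .
\]
See Le Gall (1999), Chs.~IV--VI, and Le Gall and Lin (2015), Section 2. By Fubini's theorem, $|\cR\setminus\Omega|=0$ a.e.

\item For every $\eps>0$, $\N_y$-a.e., $\zeta$ is H\"older of order $\frac12-\eps$ and $\hat W$ is H\"older of order $\frac14-\eps$. The paths $W_s$ are H\"older of order $\frac12-\eps$, uniformly in $s$ (Duquesne and Le Gall (2005), Section 6).

\item Under the measure $\N_y(d\omega)1_{[0,\sigma]}(s)ds$, the path $W_s$ is distributed as $\xi|_{[0,t]}$ under $dt\,P_y(d\xi)$. Given this path, the subtrajectories branching off it form a Poisson process with intensity $4\,dr\,\N_{\xi_r}$, $0\le r\le t$. See Le Gall (1999), Proposition IV.2 and Lemma V.5, applied to both sides of the path.

\item Let $D\ni y$ be open, and let $\tau$ be the exit time of $\xi$ from $D$. Let $\cF_D$ be the $\sigma$-field generated by the trajectory with its paths cut at their first exit from $D$. There is an $\cF_D$-measurable exit measure $X_D$ on $\cR\cap\partial D$. The subtrajectories that grow from the first exit points are called the \emph{excursions from $D$}. Given $\cF_D$, they form a Poisson process with intensity $\int X_D(dz)\N_z$. This is the special Markov property (Le Gall (1995), Section 2). For bounded $g\ge0$ and $v(y)=\N_y[1-e^{-X_D(g)}]$,
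\begin{equation}\label{e3.1}
\N_y[X_D(g)]=E_y[g(\xi_\tau);\tau<\infty]=v(y)+2E_y\int_0^\tau v(\xi_t)^2dt
\end{equation}
(Le Gall (1999), Ch.~V).
\end{enumerate}

Since $\Omega$ is open, (S1) gives $\N_y(\bar B(\eps)\subset\Omega)>0$ for $|y|=1$ and some $\eps>0$. By (S4) for the unit ball and by scaling, there is $c_0>0$ with
\begin{equation}\label{e3.2}
\N_y(\bar B(y,r)\subset\Omega)=c_0r^{-2}.
\end{equation}

For open $D$ let $I_D(\phi)=\int_0^\sigma\phi(\hat W_s)1\{W_s\text{ stays in }D\}\,ds$. Let $\cR_D$ be the support of $I_D$. Let $\Omega_D$ be the union of the open balls on which $I_D$ dominates a positive multiple of Lebesgue measure. These objects are $\cF_D$-measurable and increase with $D$. On any open set where $I_D=I$, the sets $\cR_D,\Omega_D$ agree with $\cR,\Omega$.

\subsection{Distance from an ancestral path to the boundary}
For the rest of this section fix an open set $D$, possibly $\R^d$, and $\eps\in(0,1]$. Fix $y$ with $\delta_D(y)>2\eps$. Let $\mathcal S^\eps$ be the compact set of $s$ such that $\delta_D\ge\eps$ along the whole path $W_s$. Write $\delta=\delta_{\Omega_D}$, put $q=d+0.05$ and $\beta=d-0.1$, and define
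\[
\Gamma(s)=\int_0^{\zeta_s}\frac{(\zeta_s-r)^{\beta/2}}{\delta(W_s(r))^{q}}\,dr,\qquad
\Lambda(t)=\sup\{\Gamma(s):s\in\mathcal S^{2\eps},\ |\hat W_s|=t\},
\]
with $\sup\emptyset=0$. The function $\Gamma$ is lower semicontinuous, so $\Lambda$ is Borel. Since $q>2$ and $\delta$ is Lipschitz, (S2) shows that
\begin{equation}\label{e3.3}
\Gamma(s)<\infty\quad\Longrightarrow\quad W_s(r)\in\Omega_D\text{ for all }0\le r<\zeta_s .
\end{equation}
Step 1 below is the type of Feynman--Kac computation used by Abraham and Werner (1997) and Mytnik and Perkins (2019).

\begin{lemma}\label{l3.1}
$\N_y$-a.e., $\Gamma(s)<\infty$ for a.e.\ $s\in\mathcal S^\eps$, and $\Lambda(t)<\infty$ for a.e.\ $t>0$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Put $\alpha=1.55$, $\alpha_1=1.56$ and $\kappa=\alpha_1(\alpha_1+d-2)/2$. Then $\kappa<4\lambda_0$; for $d=3$ this reads $1.9968<2$. By (S1), monotone convergence and scaling, there is $A_0$ such that
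\begin{equation}\label{e3.4}
4\,\N_z\big(\bar B(\rho)\subset\Omega,\ \cR\subset B(A_0|z|)\big)\ge\kappa|z|^{-2}\quad\text{for }|z|\ge A_0\rho .
\end{equation}
Define
\[
\phi_\rho(T)=E_0\exp\Big(-\kappa\int_0^T|\xi_u|^{-2}1\{A_0\rho\le|\xi_u|\le\eps/A_0\}\,du\Big).
\]
We claim that
\begin{equation}\label{e3.5}
\phi_\rho(T)\le C(1\wedge x)^\alpha,\qquad x=\rho/\sqrt{T\wedge1}.
\end{equation}
We may assume that $x$ is small. Let $g$ be the radial $C^1$ solution of $\frac12\Delta g=\kappa|z|^{-2}1\{|z|\ge A_0\rho\}g$ that equals $1$ on $B(A_0\rho)$. Outside this ball it is a fixed strict convex combination of $(|z|/A_0\rho)^{\alpha_1}$ and $(|z|/A_0\rho)^{2-d-\alpha_1}$.

Take $R=x^{1-\alpha/\alpha_1}\sqrt{T\wedge1}$, so that $A_0\rho\le R\le\eps/A_0$, and let $\tau_R$ be the exit time from $B(R)$. By optional stopping, the expectation defining $\phi_\rho$, with $T$ replaced by $\tau_R$, equals $1/g(R)\le C(\rho/R)^{\alpha_1}=Cx^\alpha$. Also $P_0(\tau_R>T)\le Ce^{-cT/R^2}\le Cx^\alpha$. This proves \eqref{e3.5}.

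\emph{Step 2.} For $k\in\Z$ let $\Gamma_k(s)$ be the part of the integral $\Gamma(s)$ where $\zeta_s-r\le4^{-k}$. For an integer $p\ge1$ let $\mathcal S_p=\{s\in\mathcal S^\eps:1/p\le\zeta_s\le p\}$.

Consider in (S3) a path $\xi|_{[0,t]}$ along which $\delta_D\ge\eps$, and fix $r<t$. A subtrajectory with range in $B(\xi_r,\eps)$ contributes all of its occupation measure to $I_D$. If its own set $\Omega$ also contains $\bar B(\xi_r,\rho)$, then $\delta(\xi_r)>\rho$. The increments of $\xi$ before and after time $r$ are independent Brownian motions. So \eqref{e3.4} gives
\[
\N_y\int_{\mathcal S_p}\Gamma_k(s)\,ds\le\int_{1/p}^pdt\int_0^tdr\,1\{t-r\le4^{-k}\}(t-r)^{\beta/2}\int_0^\infty\frac{q\,\phi_\rho(r)\phi_\rho(t-r)}{\rho^{q+1}}\,d\rho .
\]
One of $r$ and $t-r$ is at least $1/(2p)$, and $\alpha<q<2\alpha$. By \eqref{e3.5}, the inner integral is at most $C_p\min(r,t-r,1)^{(\alpha-q)/2}$. Since $q-\alpha<2$ and $2+\beta+\alpha-q=3.4$, we obtain
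\begin{equation}\label{e3.6}
\N_y\int_{\mathcal S_p}\Gamma_k(s)\,ds\le C_p2^{-3.4k},\qquad k\in\Z .
\end{equation}
Taking $4^{-k}\ge p$ proves the first assertion.

\emph{Step 3.} Suppose $\max\zeta\le p$, and choose $k_0$ with $4^{-k_0}\ge p$. Let $s\in\mathcal S^{2\eps}$ satisfy $\zeta_s\ge2/p$. By (S2) and continuity there is $c(\omega)>0$, independent of $s$ and of $k\ge k_0$, such that $|s'-s|\le c(\omega)2^{-4.1k}$ implies
\[
s'\in\mathcal S_p,\qquad|\zeta_{s'}-\zeta_s|\le4^{-k-2},\qquad|\hat W_{s'}-\hat W_s|\le2^{-k}.
\]
For such $s'$ we have $W_{s'}(r)=W_s(r)$ whenever $\zeta_s-r>4^{-k-1}$. Hence the part of $\Gamma(s)$ where $4^{-k-1}<\zeta_s-r\le4^{-k}$ is at most $C\Gamma_{k-1}(s')$. Average over $s'$ and sum over $k$. If $|\hat W_s|=t$, this gives
\[
\Gamma(s)\le C(\omega)\sum_{k\ge k_0}2^{4.1k}\int_{\mathcal S_p}\Gamma_{k-1}(s')\,1\big\{\big||\hat W_{s'}|-t\big|\le2^{-k}\big\}\,ds' .
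\]
The integral of the right side over $t$ is at most $C(\omega)\sum_{k\ge k_0}2^{3.1k}\int_{\mathcal S_p}\Gamma_{k-1}$, which is finite a.e.\ by \eqref{e3.6}. Finally, if $t\neq|y|$ and $p$ is large, then $\zeta_s\ge2/p$ for all $s$ with $|\hat W_s|=t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.1}(a)]
Work under $\N_0$ and take $D=\R^d$. Every component of $\Omega$ has positive $I$-measure. So it contains a point $\hat W_s$ with $\zeta_s>0$ and $\Gamma(s)<\infty$. By \eqref{e3.3}, the path $W_s$ joins this point to $0$ inside $\Omega$. We saw in (S1) that $|\partial\Omega|=0$. The statement for $P_{\delta_0}$ follows by taking a union, since only finitely many trajectories leave any given ball around $0$.
\end{proof}

\subsection{A Poincar\'e inequality away from a small set of spheres}
We now join the points of $\Omega_D$ to the root by chains of Whitney cubes, as in Smith and Stegenga (1990). The chains follow the ancestral paths.

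\begin{lemma}\label{l3.2}
$\N_y$-a.e., for every $f\in H^1(\Omega_D)$,
\[
\inf_{b\in\R}\int_{\Omega_D\cap\hat W(\mathcal S^{2\eps})}\frac{|f(z)-b|^2}{1+\Lambda(|z|)}\,dz\le C(\omega)\int_{\Omega_D}\delta^\gamma|\nabla f|^2 .
\]
\end{lemma}

\begin{proof}
In this proof all constants may depend on $\omega$. Take a Whitney decomposition of $\Omega_D$ into closed cubes $Q$ of side $\ell_Q$. The dilated cubes $Q^*=\frac98Q$ have bounded overlap, and $\delta$ is comparable to $\ell_Q$ on $Q^*$. Let $f_Q$ be the mean of $f$ on $Q^*$, and let $Q_z$ be a cube containing $z$. Lemma \ref{l3.1} and \eqref{e3.3} give $y\in\Omega_D$, and we take $b=f_{Q_y}$. The Poincar\'e inequality on cubes gives
\begin{equation}\label{e3.7}
\int_{\Omega_D}|f(z)-f_{Q_z}|^2dz\le C\int_{\Omega_D}\delta^2|\nabla f|^2\le C\int_{\Omega_D}\delta^\gamma|\nabla f|^2 .
\end{equation}

Let $z=\hat W_s\in\Omega_D$ with $s\in\mathcal S^{2\eps}$ and $\Lambda(|z|)<\infty$. By \eqref{e3.3} the path $W_s$ lies in $\Omega_D$. So the family $\mathcal C$ of cubes that it meets contains a chain of touching cubes from $Q_y$ to $Q_z$. Put $\Delta_Q=\ell_Q+\dist(z,Q)$ and $\beta'=d-0.05$. By the Poincar\'e inequality on cubes and Cauchy--Schwarz,
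\begin{align}
|f_{Q_z}-b|^2&\le C\Big(\sum_{Q\in\mathcal C}\ell_Q^{1-d/2}\|\nabla f\|_{L^2(Q^*)}\Big)^2\notag\\
&\le C\Big(\sum_{Q\in\mathcal C}\ell_Q^{2-d-\gamma}\Delta_Q^{\beta'}\Big)\int_{\Omega_D}\frac{\delta(z')^\gamma|\nabla f(z')|^2}{|z-z'|^{\beta'}}\,dz'.\label{e3.8}
\end{align}

We claim that the last sum is at most $C(1+\Gamma(s))$. The finitely many cubes with $y\in Q^*$ contribute a constant. For any other $Q\in\mathcal C$, choose $t_Q$ with $W_s(t_Q)\in Q$, and put $h=c\ell_Q^{2.02}$. If $c$ is small, (S2) shows that $t_Q\ge2h$ and that $W_s$ stays in $Q^*$ during $[t_Q-2h,t_Q]$. For $r\in[t_Q-2h,t_Q-h]$ it also gives
\[
\zeta_s-r\ge h+c\dist(z,Q)^{2.02}\ge c\Delta_Q^{2.02}.
\]
This interval therefore contributes at least $c\,\ell_Q^{2.02-q}\Delta_Q^{1.01\beta}$ to $\Gamma(s)$. The intervals have bounded overlap, $\ell_Q$ and $\Delta_Q$ are bounded, $2.02-q\le2-d-\gamma$, and $1.01\beta\le\beta'$. This proves the claim.

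Now divide \eqref{e3.8} by $1+\Lambda(|z|)$ and integrate over $z$. As $\beta'<d$, the kernel $|z-z'|^{-\beta'}$ is locally integrable. Together with \eqref{e3.7} this proves the lemma.
\end{proof}

\section{Contact Between Two Ranges}

\subsection{Contact with a fixed set}
Say that a trajectory \emph{$\rho$-overlaps} a compact set $F$ if $\bar B(z,\rho)\subset\Omega$ for some $z\in F$. Let $F^r$ be the closed $r$-neighbourhood of $F$.

\begin{lemma}\label{l4.1}
There are $C,\eta>0$ such that, for every compact $F$, every $y$ with $\dist(y,F)\ge1/4$ and every $\rho\le1/16$,
\begin{equation}\label{e4.1}
\N_y\big[I(F^{2\rho});\ \omega\text{ does not $\rho$-overlap }F\big]\le C\rho^{4+\eta}.
\end{equation}
Moreover $\N_y(\cR\cap F\ne\emptyset,\ \Omega\cap F=\emptyset)=0$.
\end{lemma}

\begin{proof}
Let $u(z)=\N_z(\omega\text{ $\rho$-overlaps }F)$. Then $u(y)\le C$ by (S1), and $u(z)\ge c_0(\dist(z,F)+\rho)^{-2}$ by \eqref{e3.2}. In particular $u\ge g:=c_0/(9\rho^2)$ on $F^{2\rho}$. Let $\tau$ be the hitting time of $F^{2\rho}$. Put $J=\int_0^\tau u(\xi_t)dt$ if $\tau<\infty$, and $J=\infty$ otherwise.

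If $\omega$ does not $\rho$-overlap $F$, then none of its subtrajectories does. So, by (S3), the left side of \eqref{e4.1} is at most
\begin{equation}\label{e4.2}
E_y\int_0^\infty1_{F^{2\rho}}(\xi_t)\exp\Big(-4\int_0^tu(\xi_r)dr\Big)dt\le\frac1{4g}E_y[e^{-4J}].
\end{equation}

We give two bounds on $J$. Let $D$ be the complement of $F^{2\rho}$, and let $v(z)=\N_z[1-e^{-gX_D(1)}]$ on $D$ and $v=g$ on $\partial D$. The special Markov property gives $v\le u$. By \eqref{e3.1}, $v(\xi_{t\wedge\tau})\exp(-2\int_0^{t\wedge\tau}v(\xi_r)dr)$ is a bounded martingale. Hence
\[
E_y[e^{-2J}]\le v(y)/g\le C\rho^2 .
\]

Next let $j\ge2$ satisfy $r_{j+1}\ge2\rho$. Start when $\xi$ first comes within distance $r_j$ of $F$, and stop when it has moved a further distance $r_{j+1}$. On $\{\tau<\infty\}$ these time intervals are disjoint and precede $\tau$, and $u\ge cr_j^{-2}$ during the $j$th. Let $T$ be the exit time of Brownian motion from the unit ball. By the strong Markov property and scaling, for a large constant $b>4$,
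\[
E_y[e^{-bJ}]\le\big(E_0[e^{-cbT}]\big)^{\log_2(1/\rho)-4}\le C\rho^3 .
\]
Define $\eta\in(0,1)$ by $4=2(1-\eta)+b\eta$. H\"older's inequality gives $E_y[e^{-4J}]\le C\rho^{2+\eta}$, and \eqref{e4.1} follows from \eqref{e4.2}.

If $\cR$ meets $F$, then $\rho^{-4-\eta}I(F^{2\rho})\to\infty$ as $\rho\to0$, by (S2). The last assertion follows from \eqref{e4.1} and Fatou's lemma.
\end{proof}

\subsection{Two trajectories started from a sphere}
From now until the end of Section 5, put $D_k=\{|z|>r_k\}$. We write $\cF_k,\cR_k,\Omega_k$ for $\cF_{D_k},\cR_{D_k},\Omega_{D_k}$, and set
\[
Y_k=r_k^{-2}X_{D_k}(1),\qquad v_k(t)=\N_y[1-e^{-tY_k}],\qquad|y|=1,\ k\ge1 .
\]
The branching process $(Y_k)$ was studied by Hong, Mytnik and Perkins (2020). By (S4), a.e.\ trajectory that enters $B(r_k)$ has $Y_k>0$.

By (S1) and (S4), $v_k$ is the $k$th iterate of $v_1$. Computing $\N_y(0\in\cR)$ by (S4) gives $v_1(\lambda_0)=\lambda_0$. The function $v_1$ is increasing and strictly concave, and $v_1(0)=0$. So $v_1(t)>t$ on $(0,\lambda_0)$ and $v_1'(\lambda_0)<1$. Fix $\lambda>0$ with $3\lambda<\lambda_0$ and $2\lambda\le c_0/4$. It follows that, for some $\theta<1$ and for $t\in\{\lambda,2\lambda\}$,
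\begin{equation}\label{e4.3}
t\le v_k(t)\uparrow\lambda_0,\qquad v_k'(t)\le C\theta^k .
\end{equation}

We shall need estimates for the truncated sets $\cR_k,\Omega_k$, while Lemma \ref{l4.1} concerns whole trajectories. A weight $e^{-\lambda Y_k}$ lets us pass from one to the other. Fix $A\ge2$ with $\N_y(\cR\not\subset B(A))\le\lambda$ for $|y|=1$. Let $\mathsf C_k$ be the event that all excursions from $D_k$ stay in $B(Ar_k)$. On $\mathsf C_k$, the sets $\cR_k,\Omega_k$ agree with $\cR,\Omega$ outside $\bar B(Ar_k)$. By (S4), scaling and the Mecke formula for Poisson processes,
\begin{equation}\label{e4.4}
\N_y(\mathsf C_k\mid\cF_k)\ge e^{-\lambda Y_k},\qquad
\N_y\big[I(B(Ar_k))1_{\mathsf C_k}\mid\cF_k\big]\ge c\,r_k^4\,Y_ke^{-\lambda Y_k}.
\end{equation}

For integers $a<m$ and $\rho>0$, put $\mathsf A=\{r_{a+1}\le|z|\le1/2\}$. We define two sets of pairs $(\omega,\omega')$; primes refer to $\omega'$.
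\begin{itemize}
\item $\mathsf P$: we have $Y_{a+1}>0$ and $Y_{a+1}'>0$, but no $z\in\cR_a'$ has $\bar B(z,r_a)\subset\Omega_a$.
\item $\mathsf Q$: the set $\cR_m\cap\cR_m'\cap\mathsf A$ is nonempty, but no $z\in\cR_m'\cap\mathsf A$ has $\bar B(z,\rho)\subset\Omega_m$.
\end{itemize}

\begin{lemma}\label{l4.2}
The following hold uniformly in $y,y'$ on the unit sphere.
\begin{enumerate}[(i)]
\item For large $a$, $\ \N_y\otimes\N_{y'}\big[e^{-\lambda(Y_{a+1}+Y'_{a+1})};\mathsf P\big]\le Cr_a^{d+\eta}$.
\item If $a,m$ are fixed and $Ar_m<r_{a+2}$, then $\N_y\otimes\N_{y'}\big[e^{-\lambda(Y_m+Y'_m)};\mathsf Q\big]\to0$ as $\rho\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By (S4), the Mecke formula and \eqref{e4.3},
\[
\N_y\big[1\{Y_{a+1}>0\}e^{-\lambda Y_{a+1}}\mid\cF_a\big]\le\min(CY_a,1)\,e^{-\lambda Y_a}.
\]
Apply this to both trajectories. Then use the second bound in \eqref{e4.4} for $\omega$ and the first for $\omega'$. The quantity in (i) is at most
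\[
Cr_a^{-4}\,\N_y\otimes\N_{y'}\big[I(B(Ar_a));\ \mathsf C_a,\ \mathsf C_a',\ Y_a'>0,\text{ no $z\in\cR_a'$ has }\bar B(z,r_a)\subset\Omega_a\big].
\]
Put $t=5Ar_a$. On this event $\omega$ does not $t$-overlap $\cR'$. Indeed, suppose $\bar B(z_0,t)\subset\Omega$ with $z_0\in\cR'$. Since $\cR'$ is connected and contains $y'$, there is $z\in\cR'$ with $|z|\ge2Ar_a$ and $|z-z_0|\le4Ar_a$. Then $z\in\cR_a'$ and $\bar B(z,r_a)\subset\Omega_a$, a contradiction. It is therefore enough to prove that
\[
g(y,y'):=\N_y\otimes\N_{y'}\big[I(B(t));\ \cR'\cap B(t)\ne\emptyset,\ \omega\text{ does not $t$-overlap }\cR'\big]\le Ct^{d+4+\eta}.
\]

Decompose $\omega$ into its excursions from $B(y,b)$, where $b\le1/4$. Their masses in $B(t)$ add up to $I(B(t))$, and if $\omega$ does not $t$-overlap $\cR'$ then none of them does. By (S4) and \eqref{e3.1}, $g(y,y')$ is at most the mean of $g(\cdot,y')$ over $\partial B(y,b)$. The same holds in the second variable, because one of the excursions of $\omega'$ must meet $B(t)$. Hence
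\begin{equation}\label{e4.5}
g(y,y')\le C\int_{B(y,1/4)}\int_{B(y',1/4)}g(z,z')\,dz'\,dz .
\end{equation}
Translate by $-z$, and put $x=-z$ and $x'=z'-z$. Now $\omega$ starts at $0$, $\omega'$ starts at $x'$, and the target ball is $B(x,t)$. We have $|x|\ge3/4$, $|x-x'|\ge3/4$ and $|x'|\le3$. For fixed $x'$, integrating over this range of $x$ gives
\[
\int I(B(x,t))\,1\{\cR'\cap B(x,t)\neq\emptyset\}\,dx\le Ct^d\,I(F^{2t})\,1\{\cR'\not\subset B(x',1/2)\},
\]
where $F=\cR'\setminus B(1/2)$. Apply \eqref{e4.1} with $\omega'$ fixed, and then (S1) to $\omega'$. This gives the required bound on $g$.

(ii) Let $\rho<r_{a+2}$. By the first bound in \eqref{e4.4}, the quantity in (ii) is at most
\[
g_\rho(y,y')=\N_y\otimes\N_{y'}\big(\cR\cap\cR'\cap\mathsf A\ne\emptyset,\ \omega\text{ does not $\rho$-overlap }\cR'\cap\mathsf A\big).
\]
If a pair has this property, then so does the pair obtained by replacing either trajectory by a suitable one of its excursions from a small ball around its starting point. So $g_\rho$ also satisfies \eqref{e4.5}. On the domain of integration $g_\rho\le C$ by (S1). Also $g_\rho\downarrow0$ pointwise, by the last assertion of Lemma \ref{l4.1} with $F=\cR'\cap\mathsf A$. Dominated convergence completes the proof.
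\end{proof}

\section{Good Balls at the Boundary (Proposition \ref{p2.1})}
Let $\mu$ be a nonzero finite measure on the unit sphere. Under $\bP_\mu$, let $\Xi$ be a Poisson family of trajectories with intensity $\int\mu(dy)\N_y$. For such a family, $Y_k$ denotes the sum over all trajectories, $Y_0=\mu(1)$, and $\cF_k$ is generated by all the truncated trajectories.

Let $\Theta_k\Xi$ be the family of excursions from $D_k$, dilated by $2^k$, with $\Theta_0\Xi=\Xi$. Then $\Theta_j\Theta_k=\Theta_{j+k}$. By (S1) and (S4), given $\cF_k$ the family $\Theta_k\Xi$ is again of this type, for a measure of total mass $Y_k$.

\subsection{Three bad events}
We use parameters $a,m,\nu,\rho,K$, to be chosen in this order. They will satisfy $a\ge1$, $m\ge a+4$, $Ar_m<r_{a+2}$ and $\rho<r_{a+2}$.

For one trajectory, call $s$ a \emph{return} if $W_s$ meets $\bar B(r_{m-1})$ and $|\hat W_s|\ge r_{a+2}$. Define $\Lambda$ as in Section 3 with $D=D_m$ and $\eps=r_m/2$, and put
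\[
U=\{z\in\Omega_m\cap D_{a+2}:\Lambda(|z|)\le K\}.
\]
Call the trajectory \emph{regular} if
\begin{enumerate}[(R1)]
\item $\cR_m\subset B(K)$, and $\{t\le1:\Lambda(t)>K\}$ has length at most $1/(16\nu)$;
\item $|U\cap B(z,\rho/2)|\ge1/K$ for every $z\in\cR_m$ with $|z|\ge r_{a+1}$;
\item $\inf_b\int_U|f-b|^2\le K^2\int_{\Omega_m}\delta_{\Omega_m}^\gamma|\nabla f|^2$ for every $f\in H^1(\Omega_m)$.
\end{enumerate}
Call it \emph{defective} if $Y_1>0$, it has no return whose path stays in $D_m$, and it is not regular. This is an $\cF_m$-measurable property. With the other parameters fixed,
\begin{equation}\label{e5.1}
\N_y\big[e^{-\lambda Y_m};\text{ defective}\big]\to0\quad\text{as }K\to\infty,
\end{equation}
and by rotation invariance the left side does not depend on the unit vector $y$.

To prove \eqref{e5.1}, use \eqref{e4.4} to replace the weight by $1_{\mathsf C_m}$. Suppose that $\mathsf C_m$ holds and that no return stays in $D_m$. Then $\cR_m\cap D_{a+2}\subset\hat W(\mathcal S^{2\eps})$. So (R1) and (R3) hold for large $K$ by Lemmas \ref{l3.1} and \ref{l3.2}. On $\mathsf C_m$ the set $\Omega_m\cap D_{a+2}$ is dense in $\cR_m\cap D_{a+2}$. So (R2) holds for large $K$, by compactness and Lemma \ref{l3.1}. Since $\N_y(Y_1>0)<\infty$, dominated convergence gives \eqref{e5.1}.

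For the family $\Xi$, let $\mathsf E=\mathsf E_1\cup\mathsf E_2\cup\mathsf E_3$, where
\begin{itemize}
\item $\mathsf E_1$: some pair of distinct trajectories lies in $\mathsf P$;
\item $\mathsf E_2$: some trajectory has a return;
\item $\mathsf E_3$: more than $\nu$ trajectories have $Y_1>0$, or some trajectory is defective, or some pair of distinct trajectories lies in $\mathsf Q$.
\end{itemize}
Note that $\mathsf E_1\in\cF_{a+1}$ and $\mathsf E_3\in\cF_m$.

\begin{lemma}\label{l5.1}
There is $M=M(a,m,\nu,\rho,K)$ such that the following holds a.s.\ on $\mathsf E^c$. The ball $B(1)$ is $M$-good for every bounded open set $O$ with
\[
\bigcup_{\omega\in\Xi}\Omega(\omega)\subset O,\qquad O\cap B(1/2)\subset\bigcup_{\omega\in\Xi}\cR(\omega).
\]
\end{lemma}

\begin{proof}
Here $C$ may depend on the five parameters. Let $\omega_j$ run over the trajectories with $Y_1>0$; the others do not enter $B(1/2)$. There are at most $\nu$ of them, and all are regular. As there is no return, their sets $\cR_m,\Omega_m$ agree with $\cR,\Omega$ in $D_{a+2}$.

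Let $f\in H^1(O)$ with $|f|\le1$, and put $e=\int_{O\cap B(K)}\delta_O^\gamma|\nabla f|^2$. We have $\Omega_m(\omega_j)\subset O\cap B(K)$. So (R3) gives $b_j\in[-1,1]$ with
\begin{equation}\label{e5.2}
\int_{U(\omega_j)}|f-b_j|^2\le K^2e .
\end{equation}

Write $i\sim j$ if $i\ne j$ and $\cR(\omega_i)\cap\cR(\omega_j)$ meets $\bar B(1/2)$. In that case there is $z\in\cR_m(\omega_j)$ with $|z|\ge r_{a+1}$ and $\bar B(z,\rho)\subset\Omega_m(\omega_i)$. If the ranges meet in $B(r_{a+1})$, this holds because the pair is not in $\mathsf P$. If they meet in $\mathsf A$, it holds because the pair is not in $\mathsf Q$.

On $B'=B(z,\rho/2)$ we have $\delta_O\ge\rho/2$. So $\int_{B'}|f-f_{B'}|^2\le Ce$, where $f_{B'}$ is the mean. Both $U(\omega_i)$ and $U(\omega_j)$ meet $B'$ in volume at least $1/K$, by (R2). With \eqref{e5.2} this gives
\begin{equation}\label{e5.3}
|b_i-b_j|^2\le Ce\quad\text{whenever }i\sim j .
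\end{equation}

For each component of the graph $\sim$, take the union of the sets $\cR(\omega_j)\cap\bar B(1/2)$ over that component. These compact sets are disjoint. Choose a Lipschitz function $h:\R^d\to[-1,1]$ which, near each of them, is constant and equal to one of the $b_j$ of that component. Then $\nabla h=0$ on $O\cap B(1/2)$.

Let $J$ be the set of $t\in[1/4,3/8]$ with $\Lambda(t)\le K$ for every $\omega_j$. By (R1), $|J|\ge1/16$. Put $\chi(z)=|J\cap[|z|,\infty)|/|J|$. Then $\chi=1$ on $B(1/4)$, $\chi=0$ off $B(3/8)$, and $|\nabla\chi|\le16\cdot1\{|z|\in J\}$ a.e. By (S1), a.e.\ $z\in O$ with $|z|\in J$ belongs to some $U(\omega_j)$. So \eqref{e5.2} and \eqref{e5.3} give
\[
\int_O|\nabla\chi|^2|f-h|^2\le256\sum_j\int_{U(\omega_j)\cap B(1/2)}|f-h|^2\le Ce .\qedhere
\]
\end{proof}

\subsection{A renewal inequality}
Let $\mathsf B_0$ be the event that some trajectory of $\Xi$ enters $B(1/2)$, but none has $\bar B(1/2)\subset\Omega$. Put $w(t)=te^{-2\lambda t}$ and
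\[
\mathsf B_n=\{\Theta_k\Xi\in\mathsf E\text{ for all }0\le k<n,\ \Theta_n\Xi\in\mathsf B_0\},\qquad p_n=\sup_\mu\frac{\bP_\mu(\mathsf B_n)}{w(Y_0)} .
\]

\begin{lemma}\label{l5.2}
The parameters can be chosen so that $\sum_n4^np_n<\infty$.
\end{lemma}

\begin{proof}
In this proof $C$ does not depend on $\mu$ or on the parameters. By \eqref{e3.2} with $r=2$, we have $\N_y(\bar B(1/2)\subset\Omega)\ge2\lambda$ for $|y|=1$. So the Mecke formula gives $\bP_\mu(\mathsf B_0)\le Cw(Y_0)$. Differentiating $\bE_\mu[e^{-tY_k}]=e^{-v_k(t)Y_0}$ and using \eqref{e4.3}, we get
\begin{equation}\label{e5.4}
\bE_\mu[w(Y_k)]\le C\theta^kw(Y_0).
\end{equation}
In particular each $p_n$ is finite. Take $a$ so large that $v_a(\lambda)\ge3\lambda$. Then for $k\ge a$ we also have
\begin{equation}\label{e5.5}
\bE_\mu[e^{-\lambda Y_k}]\le e^{-3\lambda Y_0},\qquad\bE_\mu[Y_ke^{-\lambda Y_k}]\le C\theta^kw(Y_0).
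\end{equation}

For an event $\mathsf G\in\cF_k$ define its \emph{cost at level $k$} by
\[
\|\mathsf G\|_k=4^k\sup_\mu\frac{\bE_\mu[w(Y_k);\mathsf G]}{w(Y_0)} .
\]
If $k\le n$, then $\mathsf B_n$ implies $\Theta_k\Xi\in\mathsf B_{n-k}$. Conditioning on $\cF_k$ gives
\begin{equation}\label{e5.6}
4^n\bP_\mu(\mathsf B_n\cap\mathsf G)\le\|\mathsf G\|_k\,4^{n-k}p_{n-k}\,w(Y_0).
\end{equation}
Suppose that $k\ge a$, that $j\in\{1,2\}$, and that $\mathsf G$ says that some $j$-tuple of distinct trajectories lies in a given set $\mathsf S$. We have $w(t)\le Ce^{-\lambda t}$ and $t^je^{-3\lambda t}\le Cw(t)$. So the Mecke formula and \eqref{e5.5} give
\begin{equation}\label{e5.7}
\|\mathsf G\|_k\le C4^k\sup_{|y_1|=\dots=|y_j|=1}\N_{y_1}\otimes\dots\otimes\N_{y_j}\big[e^{-\lambda\sum_iY_k(\omega_i)};\mathsf S\big].
\end{equation}

\emph{Choice of $a$.} By \eqref{e5.7} and Lemma \ref{l4.2}(i), $\|\mathsf E_1\|_{a+1}\le Cr_a^{d-2+\eta}$. Fix $a$ so that this is at most $1/8$.

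\emph{Choice of $m$.} For $i\ge m-1$, let $\mathsf R_i\in\cF_{i+1}$ be the event that there is a return whose path meets $\bar B(r_i)$ and stays in $D_{i+1}$. Let $\mathsf R_i^*\supset\mathsf R_i$ be the event that some excursion from $D_i$ leaves $B(r_{a+2})$. For $n\ge m$,
\begin{equation}\label{e5.8}
\mathsf E_2\subset\mathsf R_n^*\cup\bigcup_{i=m-1}^{n-1}\mathsf R_i .
\end{equation}
By (S1), given $\cF_i$ the mean number of excursions from $D_i$ that leave $B(r_{a+2})$ is at most $C4^{a-i}Y_i$. The Mecke formula gives
\[
\bE_\mu[w(Y_{i+1});\mathsf R_i^*\mid\cF_i]\le C4^{a-i}Y_ie^{-\lambda Y_i},\qquad
\bP_\mu(\mathsf R_n^*,\ \Theta_n\Xi\in\mathsf B_0\mid\cF_n)\le C4^{a-n}w(Y_n).
\]
By \eqref{e5.5} and \eqref{e5.4},
\begin{equation}\label{e5.9}
\|\mathsf R_i\|_{i+1}\le C4^a\theta^i,\qquad4^n\bP_\mu(\mathsf B_n\cap\mathsf R_n^*)\le C4^a\theta^nw(Y_0).
\end{equation}
Fix $m$ so large that $\sum_{i\ge m-1}C4^a\theta^i\le1/8$.

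\emph{Choice of $\nu,\rho,K$.} The number of trajectories with $Y_1>0$ has mean $CY_0$. By \eqref{e5.5} and Markov's inequality, the event that it exceeds $\nu$ has cost at level $m$ at most
\[
C4^m\sup_{t>0}\frac{\min(e^{-3\lambda t},\,t/\nu)}{w(t)},
\]
which tends to $0$ as $\nu\to\infty$. The other two parts of $\mathsf E_3$ are handled by \eqref{e5.7}, together with Lemma \ref{l4.2}(ii) and \eqref{e5.1}. So we can fix $\nu$, then $\rho$, then $K$, such that $\|\mathsf E_3\|_m\le1/4$.

Put $x_n=4^np_n$. For $n\ge m$ we have $\mathsf B_n\subset\mathsf E$. So \eqref{e5.6}, \eqref{e5.8} and \eqref{e5.9} give
\[
x_n\le\sum_{k=1}^n\eps_kx_{n-k}+C4^a\theta^n,\qquad\text{where }\eps_k\ge0\text{ and }\sum_k\eps_k\le\tfrac12 .
\]
Summing over $n$ shows that the partial sums of $(x_n)$ are bounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p2.1}]
Fix the parameters as in Lemma \ref{l5.2}, and $M$ as in Lemma \ref{l5.1}. We work under $\N_0$; the proof under $P_{\delta_0}$ is the same.

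Let $|x|>r_k$. Let $\Xi^x$ be the family of excursions from $\{|z-x|>r_k\}$, translated by $-x$ and dilated by $2^k$. By (S4) it is conditionally of law $\bP_\mu$, and $\N_0[\mu(1)]\le4^k$ by \eqref{e3.1}. Therefore
\[
\N_0(\Xi^x\in\mathsf B_{n-k})\le4^kp_{n-k}=o(4^{-n})\quad\text{as }n\to\infty,
\]
uniformly in $x$. For $k\le j<n$, the set $O=2^j(\Omega-x)$ and the family $\Theta_{j-k}\Xi^x$ satisfy the two inclusions in Lemma \ref{l5.1}. If $B(x,r_n/4)$ meets $\partial\Omega=\cR\setminus\Omega$, then $\Theta_{n-k}\Xi^x\in\mathsf B_0$. So, outside a null set, $x\in\mathcal Z_{k,n}$ implies $\Xi^x\in\mathsf B_{n-k}$.

Let $M_{k,n}$ count the $x\in(r_n/8)\Z^d$ with $r_k<|x|\le k+1$ and $\Xi^x\in\mathsf B_{n-k}$. For fixed $k$ there are $O(r_n^{-d})$ candidates, so $\N_0[r_n^{d-2}M_{k,n}]\to0$. By Fatou's lemma, $\liminf_nr_n^{d-2}M_{k,n}=0$ a.e.

By Theorem \ref{t1.1}(a), $\partial\Omega\subset\{2r_k<|z|<k\}$ for all large $k$. For such $k$ we have $\#\mathcal Z_{k,n}\le M_{k,n}$.
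\end{proof}

\section{Local Times of the Branching Random Walk (Proposition \ref{p2.2})}
Let $\ell_n(x)$ be the number of edges of $T_n$ whose parent endpoint has label $x$. Le Gall and Lin (2015) proved finite-dimensional convergence of the local times of $(S_v)$. We need uniform control, because a thin wall of missing edges could stop the walk. Lalley and Zheng (2010) proved a functional limit theorem for unconditioned branching random walks started from many particles. Here we condition on the tree and use Fourier inversion.

Let $d_T$ be the graph distance on $T_n$, and put
\[
\kappa_n=\max_{u\in T_n}\ \max_{h\ge1}\ \frac{\#\{v:d_T(u,v)\le h\}}{n\,(h/\sqrt n)^{7/4}} .
\]
The proof of the next lemma is in Appendix A.

\begin{lemma}\label{l6.1}
The sequence $(\kappa_n)$ is tight.
\end{lemma}

Call a site even or odd according to the parity of the sum of its coordinates.

\begin{lemma}\label{l6.2}
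If $k$ is an even integer and $x,y\in\Z^d$ have the same parity, then
\[
E\big[(\ell_n(x)-\ell_n(y))^k\mid T_n\big]\le C_k\Big((1+\kappa_n)\,N^{4-d}\,(|x-y|/N)^\gamma\Big)^k .
\]
\end{lemma}

\begin{proof}
Constants may depend on $k$. For $t$ in the torus $(\R/2\pi\Z)^d$, let $\|t\|$ be its distance to the subgroup $\{0,(\pi,\dots,\pi)\}$. This function is even and subadditive. The characteristic function of one step has modulus at most $e^{-c\|t\|^2}$. Since $x-y$ is even, $|e^{-it\cdot x}-e^{-it\cdot y}|\le2(|x-y|\,\|t\|)^\gamma$.

Expand the $k$th power as a sum over $k$-tuples of edges, with parent endpoints $u_1,\dots,u_k$, and let $u_0$ be the root. By Fourier inversion, the corresponding term has modulus at most
\begin{equation}\label{e6.1}
C\Big(\frac{|x-y|}N\Big)^{k\gamma}\int\prod_{j=1}^k(N\|t_j\|)^\gamma\exp\Big(-c\sum_e\|t_e\|^2\Big)dt_1\cdots dt_k .
\end{equation}
Here $e$ runs over the edges of $T_n$, and $t_e$ is the sum of those $t_j$ for which $e$ lies on the path from $u_0$ to $u_j$.

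Take a minimal spanning tree of $\{0,\dots,k\}$ for the lengths $d_T(u_i,u_j)$. Removing one of its edges $b$, of length $d_b$, splits the indices into two sets whose points are at mutual distance at least $d_b$. Let $P_b$ be the set not containing $0$, and put $\vartheta_b=\sum_{j\in P_b}t_j$.

For an integer $0\le r<d_b$, let $A_r$ be the set of vertices within distance $r$ of $\{u_j:j\in P_b\}$. It contains $u_j$ exactly when $j\in P_b$. Telescoping along the paths from $u_0$ to the $u_j$ shows that $\vartheta_b$ is a signed sum of the $t_e$ over the edges $e$ between $A_r$ and its complement. Each of the $k$ paths contains at most $2k$ such edges, and these sets of edges are disjoint for different $r$. Therefore $\sum_e\|t_e\|^2\ge c\,d_b\|\vartheta_b\|^2$ for every $b$, and so
\[
\sum_e\|t_e\|^2\ge c\sum_bd_b\|\vartheta_b\|^2 .
\]

Each $t_j$ is a signed sum of the $\vartheta_b$ over the edges $b$ at $j$. Hence $\prod_j(N\|t_j\|)^\gamma\le\prod_b(1+N\|\vartheta_b\|)^{2\gamma}$. The map $(t_j)\mapsto(\vartheta_b)$ is triangular with unit diagonal, so it preserves Haar measure. The integral in \eqref{e6.1} is thus at most $C\prod_b\psi(d_b)$, where
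\[
\psi(h)=(1+h)^{-d/2}\Big(1+\frac{N^2}{1+h}\Big)^\gamma .
\]

Recall that $n$ is a constant multiple of $N^4$, and note that $7/4>d/2+\gamma$. Write $e^-$ for the parent endpoint of $e$. Splitting distances into dyadic ranges gives, for every $u\in T_n$,
\[
\sum_e\psi(d_T(u,e^-))\le C(1+\kappa_n)N^{4-d}.
\]
For each of the finitely many trees on $\{0,\dots,k\}$, sum $\prod_b\psi(d_b)$ over all $k$-tuples of edges by removing leaves other than $0$ one at a time. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p2.2}]
List the labels $N^{-1}S_v$ along the contour of $T_n$, with time rescaled to $[0,1]$. This process converges in law, in the uniform topology, to $\hat W$ under $\N^{(1)}$. This is due to Janson and Marckert (2005); see Le Gall and Lin (2015) for the extension to $\R^d$. The contour crosses each edge twice. Hence $N^{-1}V_n$ and the measure with mass $\ell_n(x)/n$ at $x/N$ converge jointly in law to $\cR$ and $I$.

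Restrict the function $x/N\mapsto N^d\ell_n(x)/n$ to the even sites and to the odd sites, and interpolate piecewise linearly. This gives two continuous functions $L_n^{\rm e},L_n^{\rm o}$, whose supports are tight. They are tight in the uniform topology, by Lemmas \ref{l6.1} and \ref{l6.2} and Kolmogorov's criterion with $k\gamma>d$. Pass to a subsequence and use the Skorokhod representation. We may then assume that all the convergences above hold a.s., and that $L_n^{\rm e},L_n^{\rm o}$ converge uniformly to continuous limits $L^{\rm e},L^{\rm o}$. Testing against continuous functions gives
\[
L^{\rm e}+L^{\rm o}=2L .
\]
So each point of $\Omega$ has a neighbourhood $O$ on which one of $L^{\rm e},L^{\rm o}$ is bounded below by a positive constant. Since $n/N^d\ge cN$, it follows that for large $n$ either all even sites or all odd sites $x\in NO$ have $\ell_n(x)\ge\sqrt N$.

Given $T_n$, reveal the steps in depth-first order. The successive steps taken from a fixed site $x$ form an initial segment of an i.i.d.\ uniform sequence. So the probability that some site with $\ell_n(x)\ge\sqrt N$ has an incident edge missing from $G_n$ is at most
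\[
(2n+1)^d\cdot2d\,\big(1-\tfrac1{2d}\big)^{\sqrt N}.
\]
This is summable in $n$, so a.s.\ there is no such site for large $n$. Every lattice edge has one even and one odd endpoint. Covering a compact subset of $\Omega$ by finitely many of the neighbourhoods $O$ completes the proof.
\end{proof}

\appendix
\section{Proof of Lemma \ref{l6.1}}
Let $D_h(v)$ be the number of descendants of $v$ within $h$ generations, including $v$. By Theorem 1.13 of Janson (2006), the size of generation $j\ge1$ of $T_m$ has $p$th moment at most $C_pj^p$, uniformly in $m$. By the inequalities of Minkowski and Markov, for all $m$, all $h\ge1$ and all $V>0$,
\begin{equation}\label{eA.1}
P\big(D_{3h}(\text{root of }T_m)\ge V\big)\le C(h^2/V)^{16}.
\end{equation}

Let $T$ be the unconditioned tree, and let $\Sigma_j$ be a sum of $j$ independent offspring variables. Fix a plane tree $\mathsf t$ with $m\le n$ vertices. By the cycle lemma and the local limit theorem, the expected number of vertices of $T_n$ whose tree of descendants equals $\mathsf t$ is
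\[
n\,P(T=\mathsf t)\,\frac{P(\Sigma_{n-m}=n-m)}{P(\Sigma_n=n-1)}\le Cn\,P(T=\mathsf t)\sqrt{\frac n{n-m+1}} .
\]
Also $P(\#T=m)\le Cm^{-3/2}$. Summing over $V\le m\le n$ and using \eqref{eA.1}, we get
\begin{equation}\label{eA.2}
E\,\#\{v\in T_n:D_{3h}(v)\ge V\}\le CnV^{-1/2}(h^2/V)^{16}.
\end{equation}

Suppose that the ball of radius $h$ around some $u$ has at least $V$ vertices. If $u$ has height less than $2h$, then the root has $D_{3h}\ge V$. Otherwise $D_{3h}(v)\ge V$ for each of the ancestors $v$ of $u$ at distance between $h$ and $2h$. By \eqref{eA.1} and \eqref{eA.2}, such a ball exists with probability at most
\[
C\Big(1+\frac n{h\sqrt V}\Big)\Big(\frac{h^2}V\Big)^{16}.
\]
Let $b\ge1$, $h\le2\sqrt n$ and $V=b\,n(h/\sqrt n)^{7/4}=b\,h^2(n/h^2)^{1/8}$. Then the bound is at most $Cb^{-16}h^2/n$. Sum over dyadic $h$. Radii larger than $\sqrt n$ contribute at most $1$ to $\kappa_n$, so we obtain $P(\kappa_n>4b)\le Cb^{-16}$. \qed

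\end{document}
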